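# The exponent of sequential calibration: a lossless characterization and an $\tilde O(T^{8/13})$ bound

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In each of $T$ rounds, a forecaster announces $p_t\in[0,1]$ while an adversary simultaneously chooses $y_t\in\{0,1\}$. The $\ell_1$ calibration error is

$$\mathrm{Err}=\sum_{p}\Big|\sum_{t:\,p_t=p}(y_t-p)\Big|.$$

Let $\mathrm{Cal}(T)$ be the minimax expected error of a randomized forecaster against *adaptive* adversaries, who see past forecasts. Let $\mathrm{Cal}^{\rm obl}(T)\le \mathrm{Cal}(T)$ be the same quantity for *oblivious* adversaries, who do not. The growth rate of these quantities has been open since Foster and Vohra [FV].

### Previous results

**Upper bounds.** The classical bound is $O(T^{2/3})$ [FV, H]. Dagan, Daskalakis, Fishelson, Golowich, Kleinberg and Okoroafor [DDF+] improved it to $O(T^{2/3-\varepsilon})$, and Zhang [Z] obtained such a bound with an efficient algorithm. The best known bound is $O(T^{0.662942288})$, due to Dai and Fishelson [DF].

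**Lower bounds.** Qiao and Valiant [QV] proved $\Omega(T^{0.528})$. The best known bound is $\Omega(T^{0.54389})$ [DDF+].

**Structure.** These improvements all go through sign-preservation games. The known reductions in the two directions do not match, so solving those games would not by itself have determined the exponent. The usual reduction from adaptive to oblivious adversaries works for smooth calibration but fails for $\ell_1$ calibration [JG]. To my knowledge, it was not known whether the two kinds of adversary give the same exponent.

### New results

**Theorem 1.** $\mathrm{Cal}(T)=O(T^{8/13}\log^2T)$, where $8/13=0.6153\ldots$

**Theorem 2.** Let $d^*$ be the constant defined by the extremal inequality (1) below. Then

$$T^{1-1/d^*-o(1)}\le \mathrm{Cal}^{\rm obl}(T)\le \mathrm{Cal}(T)\le O(T^{1-1/d^*}\log^4T).$$

**Theorem 3.** $\mathrm{Cal}^{\rm obl}(T)=\Omega(T^{0.55})$.

Theorem 2 settles the structural problem. The calibration exponent exists, adaptivity does not change it, and a sign-preservation inequality determines it exactly. Theorems 1 and 3 narrow its range from $[0.5438,\,0.6630]$ to $[0.55,\,0.6154]$.

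I do not determine the numerical value of $d^*$. As in [DDF+, DF], the forecaster comes from the minimax theorem and is not claimed to be efficient.

### Related methods

The method resembles the *calibration-and-tracking* principle that Du, Lu, Wang, Wang, Yan and Yang [DLW+] use for pricing. One tracks a moving target from one side, behind a buffer that dominates the sampling noise, and resets the accumulated discrepancy when the target crosses over. The cost of the buffer is balanced against the cost of resetting. Their lower bound works block by block: either the learner pays for a costly action, or anti-concentration forces a loss.

Here the target is the conditional mean of $y_t$. One-sided placement and removal of *bias* already appear in [DDF+, DF], where the noise is paid for separately. I reset the *realized* error, noise included. A buffer of width $w$ then confines the noise to $O(w^{-1}\log T)$, and this is paid only where the error is never reset. This makes the reduction lossless.

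Theorem 1 also needs a new convexity inequality, Lemma 5. Its weights have the form used by Tsallis-entropy bandit algorithms [AB]. Lemma 8 is a variant of the oblivious reduction in [DDF+], and the composition of strategies in Section 6 follows [QV].

Throughout, $T\ge2$, logarithms are natural, and $c,C$ denote positive absolute constants.

## 2. Walks

A *walk* is an adapted process on a finite filtered probability space $(\mathcal F_t)$ with finitely many times. At each time it is either idle or occupies a position. Non-idle times are called *steps*, and sums over $t$ range over steps. We use two kinds of walk.

* In an **interval walk**, positions are nonempty open intervals $J_t\subseteq(0,1)$. The event $R_t$ says that every later position lies entirely to the right of $J_t$. The event $L_t$ says the same with "left".
* In a **site walk** on $[n]$, positions are integers $x_t\in[n]$, and consecutive steps have different positions. The event $R_t$ says that every later position is at least $x_t$. The event $L_t$ says that every later position is at most $x_t$.

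In both cases the *survival probabilities* are

$$\alpha_t=\mathbb P(R_t\mid\mathcal F_t),\qquad \beta_t=\mathbb P(L_t\mid\mathcal F_t).$$

A walk is *$\pi$-balanced*, for $0<\pi\le1$, if $\alpha_t,\beta_t\ge\pi$ at every step.

**Definition.** $d^*$ is the least $d\ge2$ such that every interval walk satisfies

$$\mathbb E\sum_t |J_t|^{d-2}(\alpha_t\beta_t)^{d/2}\le1. \tag{1}$$

The left side is continuous and nonincreasing in $d$. At $d=3$ it is at most $\mathbb E\sum_t|J_t|\mathbf 1_{R_t}$, which is at most $1$ because the intervals counted are disjoint. So $d^*$ exists and lies in $[2,3]$.

Let $W(n,\pi)$ be the supremum, over $\pi$-balanced site walks on $[n]$, of

$$\mathbb E\,\#\{x:\ x_t=x\text{ and }R_t\text{ holds for some step }t\}.$$

This expectation is at most $n$, and it is also at most $\mathbb E\sum_t\alpha_t$.

## 3. A tracking-and-reset forecaster

**Proposition 4.** Let $K\ge1$ be an integer with $2^K\le T$, and put $\lambda=2^{-K}$. Then

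$$\mathrm{Cal}(T)\le C\log^2T\,\Big(\lambda T+\lambda^{-1}+\sum_{k=1}^K2^k\,W(2^k,\lambda2^{k-1})\Big).$$

### 3.1 Choosing the buffers

A *planner* receives points $z_1,\dots,z_m\in\{0,\lambda,2\lambda,\dots,1\}$ one at a time. The length $m\le T$ is not announced. After seeing $z_j$, it chooses a level $k_j\in\{0,\dots,K\}$ and a sign $\sigma_j\in\{+,-\}$.

Write $i_k(z)=\lfloor2^kz\rfloor$. Call an index $j$

* *$(k,+)$-surviving* if $i_k(z_{j'})\ge i_k(z_j)-2$ for all $j'>j$;
* *$(k,-)$-surviving* if $i_k(z_{j'})\le i_k(z_j)+2$ for all $j'>j$.

These properties depend only on the input. A cell $(k,i)$ is *charged* if some $j$ with $k_j=k$ and $i_k(z_j)=i$ is $(k,+)$- or $(k,-)$-surviving. Define

$$\mathrm{cost}=\sum_j2^{-k_j}\,\mathbf 1\{j\text{ is }(k_j,\sigma_j)\text{-surviving}\}+\sum_{(k,i)\text{ charged}}2^k .$$

**Claim.** Some deterministic planner has cost at most $(2K+2)V$ on every input, where

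$$V=\lambda T+2+12\sum_{k=1}^K2^kW(2^k,\lambda2^{k-1}).$$

*Proof.* First suppose that the input is random with a known law. Let $s_{j,k}^{\pm}$ be the probability that $j$ is $(k,\pm)$-surviving, given $z_1,\dots,z_j$. Choose $k_j$ to be the least $k$ with

$$2^{-k}\min(s^+_{j,k},s^-_{j,k})\le\lambda .$$

The level $k=K$ always qualifies. Choose $\sigma_j$ to attain the minimum. The first sum in the cost then has expectation at most $\lambda T$. Level $0$ contributes at most $2$ to the second sum.

Fix $k\ge1$ and a residue modulo $3$. List the indices $j$ for which $k_j=k$ and $i_{k-1}(z_j)$ has this residue. From each maximal run of equal values of $i_{k-1}(z_j)$ in the list, keep only the first index. The kept values form a site walk on at most $2^k$ sites.

If a listed index is $(k-1,+)$-surviving, the congruence condition shows that the first index of its run satisfies $R$. The same holds for $-$ and $L$. By minimality of $k_j$, the walk is therefore $\lambda2^{k-1}$-balanced.

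Survival at level $k$ implies survival at level $k-1$, and each cell of level $k-1$ contains at most two cells of level $k$. There are three residues and two directions. So the expected number of charged cells at level $k$ is at most $12\,W(2^k,\lambda2^{k-1})$, and the expected cost is at most $V$.

There are finitely many inputs and finitely many deterministic planners. By the minimax theorem, some randomized planner has expected cost at most $V$ on every fixed input.

Define a deterministic planner that, on each input prefix, takes the randomized planner's most likely action. That action has probability at least $1/(2K+2)$. Each term in the deterministic planner's cost is caused by a single action, so the randomized planner incurs the same term with at least that probability. The claim follows. ∎

Because this planner is deterministic, its guarantee also holds for adaptively generated inputs.

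### 3.2 Proof of Proposition 4

Restrict forecasts to multiples of $\lambda$. By the minimax theorem, as in [H], it suffices to respond to a known randomized adversary. We may therefore assume that the forecaster knows $q_t=\mathbb P(y_t=1\mid\text{history})$.

**Registers.** For $0\le k\le K$ and $0\le i\le2^k$, create two registers $(k,i,+)$ and $(k,i,-)$ of width $w=2^{-k}$. Their *locations* are $(i-1)w$ and $(i+2)w$ respectively.

Using a register with location $p$ means forecasting $p$, clipped to $[0,1]$, and adding $y_t-p$ to the register's *balance* $\Delta$. Balances start at $0$. Since $p\in[-1,3]$, they change by at most $3$ per round.

For a location outside $[0,1]$, all increments have the same sign, and clipping only reduces their size. Hence $\mathrm{Err}$ is at most the sum of the final values of $|\Delta|$.

**The forecaster.** Round $t$ is of one of two types.

* **Reset.** If some register has $\Delta>3$ and $q_t\le p-w$, or has $\Delta<-3$ and $q_t\ge p+w$, use the first such register in a fixed order.
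* **Tracking.** Otherwise, feed $z=\lambda\lfloor q_t/\lambda\rfloor$ to the planner, receive $(k,\sigma)$, and use the register $(k,i_k(q_t),\sigma)$.

The planner's input consists of the tracking rounds only. Note that $i_k(z)=i_k(q_t)$. In a tracking round, $q_t-p$ has sign $\sigma$ and $w\le|q_t-p|\le2w$.

**Uncharged cells.** A register never used for tracking has balance $0$. Otherwise, consider its last tracking use. If its cell is uncharged, that use survives in neither direction. So some later tracking round has $q_t\le p-w$, and another has $q_t\ge p+w$.

No reset was available in those two rounds. Thus $\Delta\le3$ at the start of one, and $\Delta\ge-3$ at the start of the other. Increments have size at most $3$, so $|\Delta|\le3$ at some moment after the last tracking use. From then on the register is never used.

There are at most $8/\lambda$ registers, so uncharged cells contribute at most $24/\lambda$.

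**Charged cells.** Put $\Gamma=\log(16T^3)$. With probability at least $1-1/T$, every register and every $s<T$ satisfy

$$\Big|\sum_{t>s,\ \text{register used}}(y_t-q_t)\Big|\le w\cdot\#\{\text{uses after }s\}+\Gamma/w. \tag{2}$$

Indeed, Hoeffding's lemma shows that $\exp(\pm w(y_t-q_t)-w^2)$ has conditional mean at most $1$. Markov's inequality and a union bound then give (2). The exceptional event adds at most $1$ to the expected error.

Assume (2), and suppose a register of level $k$ ends with $\Delta>3$. Let $s$ be the last round in which its balance moves from at most $3$ to above $3$. The balance is then at most $6$, so its final value satisfies

$$\Delta\le6+\Gamma/w+\sum_{t>s,\ \text{register used}}(q_t-p+w).$$

Reset uses contribute nonpositive terms, as do tracking uses with sign $-$.

A tracking use with sign $+$ contributes at most $3w$, and it must be $(k,+)$-surviving. Otherwise a later tracking round would have $q_t\le p-w$ while $\Delta>3$, and that round would have been a reset.

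The case $\Delta<-3$ is symmetric. Summing over registers gives

$$\mathrm{Err}\le24/\lambda+C\,\Gamma\cdot\mathrm{cost}.$$

The Claim completes the proof. ∎

## 4. A survival inequality, and the proof of Theorem 1

We show that a walk cannot have many steps at which both survival probabilities are large.

### 4.1 A convex potential

For $\mu,\nu\in[0,\infty)^n$ and $0\le j\le n$, put

$$M_j=\sum_{x>j}\mu(x)+\sum_{x\le j}\nu(x),\qquad Z(v)=\sum_{j=0}^n(M_j+v)^{-2}.$$

Fix $\Lambda>0$. With $\varphi(r)=r\log r$ and $\varphi(0)=0$, define

$$U(\mu,\nu)=-\frac12\int_0^\Lambda\log\frac{v^2Z(v)}{n+1}\,dv,\qquad 
\Psi=U+\frac32\sum_x\big(\varphi(\mu(x))+\varphi(\nu(x))\big).$$

Let $S$ be the total mass of $\mu$ and $\nu$. Since $0\le M_j\le S$,

$$0\le U\le\int_0^\Lambda\log(1+S/v)\,dv. \tag{3}$$

The same bound on the integrand shows that $\Psi$ is continuous. Also $\Psi(0,0)=0$.

For $z\in[n]$, let $\mathcal K_z$ be the cone of pairs with $\mu$ supported on $\{1,\dots,z\}$ and $\nu$ supported on $\{z,\dots,n\}$.

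**Lemma 5.** $\Psi$ is convex on each $\mathcal K_z$.

*Proof.* By continuity, it suffices to check second derivatives in the relative interior. Fix a direction $(\dot\mu,\dot\nu)$, and let $h_j$ be the corresponding derivative of $M_j$. Put

$$\mathcal E_1=\sum_{x\le z}\frac{\dot\mu(x)^2}{\mu(x)},\qquad \mathcal E_2=\sum_{x\ge z}\frac{\dot\nu(x)^2}{\nu(x)}.$$

The second derivative of $\Psi-U$ is $\frac32(\mathcal E_1+\mathcal E_2)$.

Write $u_j=1/(M_j+v)$, and let $\langle\cdot\rangle$ denote the average over $j$ with weights proportional to $u_j^2$. Differentiating twice gives

$$-U''=\int_0^\Lambda Q\,dv,\qquad Q=3\langle h^2u^2\rangle-2\langle hu\rangle^2 .$$

Define $Q_1$ and $Q_2$ by the same formula, averaging only over $j<z$ and only over $j\ge z$ respectively. Both are nonnegative. It suffices to prove

$$Q\le\tfrac32(Q_1+Q_2)\qquad\text{and}\qquad\int_0^\infty Q_i\,dv\le\mathcal E_i. \tag{4}$$

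*First inequality.* Let the two groups have total weights $\theta_1=(1+\eta)/2$ and $\theta_2=(1-\eta)/2$. Let $m_i$ and $V_i$ be the mean and variance of $hu$ within group $i$. Then $Q_i=m_i^2+3V_i$, and

$$Q=3\theta_1V_1+3\theta_2V_2+\theta_1m_1^2+\theta_2m_2^2+2\theta_1\theta_2(m_1-m_2)^2 .$$

With $s=m_1+m_2$ and $\delta=m_1-m_2$, this gives

$$\tfrac32(Q_1+Q_2)-Q\ge\tfrac12\big(s^2-\eta s\delta+\eta^2\delta^2\big)\ge0.$$

*Second inequality.* By symmetry take $i=1$, and now average only over $j<z$. Here $M_j=\sum_{j<x\le z}\mu(x)$. Put $e_j=\sum_{j<x\le z}\dot\mu(x)^2/\mu(x)$. By Cauchy–Schwarz,

$$h_j^2\le M_je_j,\qquad(h_j-h_{j'})^2\le(M_j-M_{j'})(e_j-e_{j'}).$$

For any $g_j(v)$ we have $\frac d{dv}\langle g\rangle=\langle\partial_vg\rangle-2\,\mathrm{Cov}(g,u)$. In particular,

$$\frac d{dv}\langle h^2u\rangle=-3\langle h^2u^2\rangle+2\langle h^2u\rangle\langle u\rangle .$$

Let primes denote an independent copy of the index. Since $uu'(M-M')=u'-u$,

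$$Q_1+\frac d{dv}\langle h^2u\rangle=\big\langle uu'(h-h')^2\big\rangle\le\big\langle(u'-u)(e-e')\big\rangle=-2\,\mathrm{Cov}(e,u)=\frac d{dv}\langle e\rangle .$$

Thus $Q_1\le\frac d{dv}\langle e-h^2u\rangle$. Each $e_j-h_j^2u_j$ lies in $[0,\mathcal E_1]$, so integrating proves (4). ∎

### 4.2 Counting steps that may survive in both directions

**Proposition 6.** Take any site walk on $[n]$ and any $a,b\in(0,1]$. Let $N$ be the expected number of steps with $\alpha_t\ge a$ and $\beta_t\ge b$. Then

$$N\le60\sqrt{n+1}\,(ab)^{-3/2}.$$

*Proof.* Call these steps *marked*. Assume $N>0$ and take $\Lambda=2N$. Define

$$\mu_t(x)=\sum_{\substack{s\le t\text{ marked}\\x_s=x}}\frac{\mathbb P(R_s\mid\mathcal F_t)}{\alpha_s},\qquad
\nu_t(x)=\sum_{\substack{s\le t\text{ marked}\\x_s=x}}\frac{\mathbb P(L_s\mid\mathcal F_t)}{\beta_s}.$$

This pair lies in $\mathcal K_z$, where $z$ is the most recent position. The passage from time $t-1$ to time $t$ has two stages.

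**Stage 1: update the conditional probabilities.** This is a martingale step. Coordinates that were zero stay zero, so the pair remains in its previous cone. By Lemma 5 and Jensen's inequality, $\mathbb E\Psi$ does not decrease.

**Stage 2: if $t$ is marked, add $1$ to both $\mu(x_t)$ and $\nu(x_t)$.** This raises every $M_j$ by exactly $1$.

Just before the addition, the pair lies in $\mathcal K_{x_t}$, so $M_{x_t-1}=\mu(x_t)$ and $M_{x_t}=\nu(x_t)$. One of these is zero, because the previous position, if there is one, differs from $x_t$. Hence $v^{-2}\le Z(v)\le(n+1)v^{-2}$ at this moment. The addition therefore increases $U$ by

$$\frac12\int_0^1\log Z(v)\,dv-\frac12\int_\Lambda^{\Lambda+1}\log Z(v)\,dv\ \ge\ G:=1+\log\Lambda-\tfrac12\log(n+1).$$

Next consider the entropy terms. Let $A_t$ be the sum of $1/\alpha_s$ over marked $s\le t$ such that $x_s=x_t$ and no position between times $s$ and $t$ is below $x_t$. Define $B_t$ symmetrically, using $\beta_s$ and "above".

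After the addition, $\mu_t(x_t)=\alpha_tA_t$ and $\nu_t(x_t)=\beta_tB_t$. Since $\varphi(r)-\varphi(r-1)\ge\log r$ for $r\ge1$, summing over time gives

$$\mathbb E\Psi_{\rm final}\ge NG+\tfrac32N\log(ab)+\tfrac32\,\mathbb E\sum_{t\text{ marked}}\log(A_tB_t). \tag{5}$$

**The final value.** At the end, $\mu(x)$ is the sum of $1/\alpha_t$ over the marked steps at $x$ for which $R_t$ holds. The successive partial sums are the corresponding values $A_t$. Convexity of $\varphi$ gives

$$\sum_x\varphi(\mu(x))\le\sum_{t\text{ marked}}\frac{\mathbf 1_{R_t}}{\alpha_t}(1+\log A_t).$$

Because $A_t$ is $\mathcal F_t$-measurable, the right side has expectation $\mathbb E\sum_{t\text{ marked}}(1+\log A_t)$. The same argument applies to $\nu$.

The final total mass has mean $2N=\Lambda$. So (3) and Jensen's inequality give $\mathbb EU\le2\Lambda\log2$. Therefore

$$\mathbb E\Psi_{\rm final}\le4N\log2+3N+\tfrac32\,\mathbb E\sum_{t\text{ marked}}\log(A_tB_t). \tag{6}$$

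Comparing (5) with (6) yields $N\le8e^2\sqrt{n+1}\,(ab)^{-3/2}$, and $8e^2<60$. ∎

### 4.3 Proof of Theorem 1

For a $\pi$-balanced site walk, Proposition 6 gives

$$\mathbb E\sum_t\alpha_t=\int_0^1\mathbb E\,\#\{t:\alpha_t\ge a\}\,da\le60\sqrt{n+1}\,\pi^{-3/2}\int_0^1\max(a,\pi)^{-3/2}\,da .$$

The last integral is at most $3\pi^{-1/2}$. Hence

$$W(n,\pi)\le\min\{n,\ 180\sqrt{n+1}\,\pi^{-2}\}.$$

The sum in Proposition 4 is therefore at most

$$\sum_k\min\{4^k,\ C\lambda^{-2}2^{-k/2}\}=O(\lambda^{-8/5}),$$

as one sees by splitting it at $2^k=\lambda^{-4/5}$. Taking $\lambda\asymp T^{-5/13}$ proves Theorem 1. ∎

## 5. The upper bound in Theorem 2

In a site walk, a step can survive a return to its own site. In an interval walk it cannot. The next lemma shows that this difference costs only a logarithm.

**Lemma 7.** With $d=d^*$, we have $W(n,\pi)\le C\log(4/\pi)\,n^{d-2}\pi^{1-d}$.

*Proof.* Take a $\pi$-balanced site walk. Append a final move to $0$ or $n+1$, chosen by an independent fair coin. This halves every $\alpha_t$ and $\beta_t$. We use the same letters for the new events and probabilities, so that $\alpha_t,\beta_t\ge\pi/2$. Below, "step" means an original step.

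Let $r_t$ and $l_t=1-r_t$ be the probabilities, given $\mathcal F_t$, that the next move goes right and left. Both are positive. Put $h=\log(4/\pi)$ and $\epsilon=1/(2h)$.

**Thinning.** Given the entire outcome of the underlying probability space, *retain* steps independently as follows. Retain $t$ with probability $\epsilon l_t$ if the next move goes right, and with probability $\epsilon r_t$ if it goes left. Then

$$\mathbb P(t\text{ retained}\mid\mathcal F_t)=2\epsilon r_tl_t.$$

Reveal the decision about $t$ at time $t$. The retained steps, with $J_t=((x_t-1)/n,\,x_t/n)$, form an interval walk in this enlarged filtration.

At a step $t$, the retention probabilities of all earlier steps are $\mathcal F_t$-measurable. So the earlier decisions carry no further information about the future.

**Survival after thinning.** Fix a step $t$, and let $H$ be the sum of $l_s$ over later steps $s$ with $x_s=x_t$. On $R_t$, each of these steps is followed by a move to the right.

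The factor $e^{l_s}\mathbf 1\{\text{the move after }s\text{ goes right}\}$ has conditional mean $(1-l_s)e^{l_s}\le1$, and it is known by the next step. Multiplying these factors gives $\mathbb E[e^H\mathbf 1_{R_t}\mid\mathcal F_t]\le1$. Hence

$$\mathbb P(R_t,\ H\le h\mid\mathcal F_t)\ge\alpha_t-e^{-h}\ge\alpha_t/2 .$$

On this event, $t$ is retained with probability $\epsilon l_t$. Independently, with probability at least $1-\epsilon h=1/2$, no later visit to $x_t$ is retained. So a retained step $t$ has right survival probability in the interval walk at least

$$\frac{(\alpha_t/2)\,\epsilon l_t/2}{2\epsilon r_tl_t}=\frac{\alpha_t}{8r_t}.$$

Symmetrically, its left survival probability is at least $\beta_t/(8l_t)$.

**Conclusion.** Applying (1) to the interval walk gives

$$n^{d-2}\ge\mathbb E\sum_t2\epsilon r_tl_t\Big(\frac{\alpha_t\beta_t}{64r_tl_t}\Big)^{d/2}\ge2\epsilon\,8^{-d}(\pi/2)^{d-1}\,\mathbb E\sum_t\alpha_t ,$$

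where the second inequality uses $d\ge2$. Since $d\le3$, the lemma follows. ∎

By Lemma 7, each term of the sum in Proposition 4 is $O(\lambda^{1-d^*}\log T)$. Taking $\lambda\asymp T^{-1/d^*}$ gives

$$\mathrm{Cal}(T)=O(T^{1-1/d^*}\log^4T).$$

## 6. Oblivious lower bounds

### 6.1 From a walk to an adversary

**Lemma 8.** Suppose a $\pi$-balanced interval walk has all its intervals of length $w$. Suppose it always has at most $m$ steps, and has $N>0$ steps in expectation. If $T\ge m\lceil w^{-2}\rceil$, then

$$\mathrm{Cal}^{\rm obl}(T)\ge\frac{c\,\pi N}{w\log T}-1.$$

*Proof.* Number the steps $j=1,\dots,\tau$, and write $\mathcal F_j$ for the information at the $j$-th step. Let $I_j$ be the image of its interval under $x\mapsto(1+x)/3$. Let $z_j$ be the least multiple of $w/9$ in the closed middle third of $I_j$.

The adversary samples the walk. For each step $j$, it outputs a block of $\lceil w^{-2}\rceil$ independent $\mathrm{Bernoulli}(z_j)$ bits. It fills the remaining rounds with all ones or all zeros, chosen by a fair coin.

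Let $\mathcal C$ be the calibration error at the end of the last block. Ones cannot reduce positive errors, and zeros cannot reduce negative errors. Hence $\mathbb E\,\mathrm{Err}\ge\frac12\mathbb E\mathcal C$.

We may assume that the forecaster is deterministic. Two facts are used below.

* Given the whole walk and the past outcomes, each bit in block $j$ has mean $z_j$.
* Given $\mathcal F_j$, the play through block $j$ is independent of the future of the walk.

Let

$$B=\mathbb E\sum_j\sum_{t\in\text{block }j}|z_j-p_t|.$$

**Large $B$ forces error.** Fix $p\in[0,1]$. Let $\sigma_j=1$ if $z_j\ge p$, and $\sigma_j=-1$ otherwise. Let $S_j$ be the event that all later signs equal $\sigma_j$. Since the walk is $\pi$-balanced, $\mathbb P(S_j\mid\mathcal F_j)\ge\pi$. Put $h_j=\mathbb P(j<\tau,\ \sigma_{j+1}\ne\sigma_j\mid\mathcal F_j)$, and for $\tau\ge1$ define

$$f(p)=\frac{\sigma_\tau}2+\sum_{i\le\tau}\sigma_ih_i\frac{\mathbf 1_{S_i}}{\mathbb P(S_i\mid\mathcal F_i)}.$$

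For $j\le\tau$ we have

$$\frac{\sigma_\tau}2=\frac{\sigma_j}2-\sum_{j\le i<\tau}\sigma_i\mathbf 1\{\sigma_{i+1}\ne\sigma_i\}.$$

In expectation given $\mathcal F_j$, the last sum cancels the terms of $f$ with $i\ge j$. Each nonzero term of $f$ with $i<j$ has sign $\sigma_j$. Thus $\sigma_j\,\mathbb E[f(p)\mid\mathcal F_j]\ge1/2$. Summing over the rounds of all blocks gives

$$B/2\le\mathbb E\sum_tf(p_t)(y_t-p_t)\le\mathbb E\big[\|f\|_\infty\,\mathcal C\big].$$

We have $\|f\|_\infty\le\frac12+H/\pi$, where $H=\max_p\sum_ih_i\mathbf 1_{S_i}\le T$. As in Lemma 7, for fixed $p$ and $i$, the variable $\mathbf 1\{i\le\tau\}\mathbf 1_{S_i}\exp(\sum_{j\ge i}h_j)$ has mean at most $1$.

The signs depend on $p$ only through $\lceil9p/w\rceil$, which takes at most $11T$ values. Hence $\mathbb P(H>x)\le11T^2e^{-x}$. Taking $x=\log(11T^4)$ and using $\mathcal C\le T$, we obtain

$$\pi B\le C\log T\,(\mathbb E\mathcal C+1). \tag{7}$$

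**Small $B$ forces error.** Let $D_j$ be the sum of $y_t-p_t$ over all rounds through block $j$ in which $p_t\in I_j$. Define

$$g(p)=\sum_j\mathbf 1\{p\in I_j\}\big(\mathbf 1\{R_j,\ D_j>0\}-\mathbf 1\{L_j,\ D_j<0\}\big).$$

The intervals for which $R_j$ or $L_j$ holds are disjoint, so $|g|\le1$. On $R_j$, each later increment $y_t-p_t$ with $p_t\in I_j$ has nonnegative conditional mean. On $L_j$, it has nonpositive conditional mean. Therefore

$$\mathbb E\mathcal C\ge\mathbb E\sum_tg(p_t)(y_t-p_t)\ge\mathbb E\sum_j\big(\mathbf 1_{R_j}D_j^++\mathbf 1_{L_j}D_j^-\big)\ge\pi\,\mathbb E\sum_j|D_j|.$$

Condition on $\mathcal F_j$ and on the play before block $j$. Let $b_j$ be the conditional mean of $\sum|z_j-p_t|$ over the block. With sums over the block,

$$D_j=\text{const}+\sum(y_t-z_j)-\sum(y_t-z_j)\mathbf 1\{p_t\notin I_j\}+\sum(z_j-p_t)\mathbf 1\{p_t\in I_j\}.$$

We bound the three sums in turn.

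* The first is a centered binomial with point masses $O(w)$. Together with the constant, it has mean absolute value at least $c_1/w$, for an absolute $c_1>0$.
* The second is a martingale. Since $p_t\notin I_j$ implies $|z_j-p_t|\ge w/9$, its second moment is at most $9b_j/w$.
* The third has mean absolute value at most $b_j$.

So the conditional mean of $|D_j|$ is at least

$$c_1/w-3\sqrt{b_j/w}-b_j\ge c_1/(2w)-Cb_j.$$

Summing over blocks gives

$$\mathbb E\mathcal C\ge c_1\pi N/(2w)-C\pi B. \tag{8}$$

Combining (7) and (8) proves the lemma. ∎

### 6.2 Amplifying a violation of (1)

**Proposition 9.** If $2\le d<d^*$, then $\mathrm{Cal}^{\rm obl}(T)=\Omega(T^{1-1/d}/\log T)$, with a constant depending on $d$.

*Proof.* To *compose* two interval walks, replace each step $J_t$ of the first by an independent copy of the second, rescaled into $J_t$ and revealed step by step. Lengths multiply. Each survival probability is at least the product of the corresponding outer and inner probabilities.

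Choose a walk for which the left side of (1) equals some $\Sigma>1$. Label each step by $(|J_t|,\alpha_t,\beta_t)$, and multiply labels coordinatewise under composition.

In the $k$-fold composition, the left side of (1), computed from the labels, equals $\Sigma^k$. The number of distinct labels is only polynomial in $k$. So for some $k$ there is a label $(w_0,\alpha_0,\beta_0)$ whose expected number of steps $N_0$ satisfies

$$N_0\,w_0^{d-2}(\alpha_0\beta_0)^{d/2}>1.$$

Make all other steps idle, which can only increase survival probabilities. Then compose this walk with its mirror image.

The resulting walk is $\pi$-balanced with $\pi=\alpha_0\beta_0$. Its intervals have length $w=w_0^2$, and its expected number of steps is

$$N=N_0^2>w^{2-d}\pi^{-d}\ge1. \tag{9}$$

Now take the $k$-fold composition of this new walk. Its number of steps $\tau_k$ is the size of generation $k$ in a Galton–Watson process with bounded offspring and mean $N>1$. Hence $\mathbb E\tau_k=N^k$ and $\mathbb E\tau_k^2\le AN^{2k}$, with $A$ independent of $k$.

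Stop the walk after $m_k=\lceil AN^k\rceil$ steps. Since $(x-m)^+\le x^2/(4m)$, at least $3N^k/4$ steps remain in expectation. The stopped walk is still $\pi^k$-balanced.

Put $T_k=m_k\lceil w^{-2k}\rceil\asymp(N/w^2)^k$. For large $T$, take the largest $k$ with $T_k\le T$, so that $T\asymp T_k$. Lemma 8 gives

$$\mathrm{Cal}^{\rm obl}(T)\ge\frac{c\,(\pi N/w)^k}{\log T}-1.$$

By (9), $\pi N/w\ge(N/w^2)^{1-1/d}$. The proposition follows. ∎

### 6.3 An explicit walk, and the proofs of Theorems 2 and 3

Divide $(0,1)$ into $15$ equal cells. Consider the following four-step interval walk, in which all choices are independent and fair.

1. Occupy cell $8$.
2. Move two cells to the left or right.
3. Move one cell to the left or right.
4. Occupy the whole interval to the left or to the right of the current cell.

At the four steps, $\alpha_t=\beta_t$ equals $\frac14,\frac14,\frac12,1$ respectively. The last interval consists of $4$, $6$, $8$ or $10$ cells, each with probability $\frac14$.

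At $d=20/9$, the left side of (1) is therefore

$$15^{-2/9}\Big[2\cdot4^{-20/9}+2^{-20/9}+\tfrac14\big(4^{2/9}+6^{2/9}+8^{2/9}+10^{2/9}\big)\Big].$$

The bracket exceeds

$$0.091+0.214+\tfrac14(1.360+1.489+1.587+1.668)=1.831,$$

while $15^{2/9}<1.826$. So (1) fails at $d=20/9$, and $d^*>20/9$.

Proposition 9 with any $d\in(20/9,d^*)$ gives an exponent strictly greater than $1-9/20=0.55$. This proves Theorem 3.

Letting $d\uparrow d^*$ in Proposition 9 gives the lower bound in Theorem 2. The upper bound was proved in Section 5. ∎

Together, the three theorems give $20/9<d^*\le13/5$. What remains of the exponent problem is to find the critical value of $d$ in inequality (1).
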